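# The spectrum of simultaneous approximation to the powers of a real number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schleischitz proved that $\lambda_n(\xi)=(\lambda_1(\xi)-n+1)/n$ whenever $\lambda_n(\xi)>1$. We show that this identity persists down to the Dirichlet bound $1/n$, for all $n$ at once, on a subset of full Hausdorff dimension of each level set of $\lambda_1$. We also determine the joint spectrum of $(\lambda_1,\lambda_n)$ completely. In particular the spectrum of $\lambda_n$ is $[1/n,\infty]$ for every $n$, which solves a problem of Bugeaud and Laurent. It remains the whole interval on the middle-third Cantor set. The method also determines the joint spectrum of Mahler's exponents $(w_n)_{n\ge1}$.

## 1. Introduction

Let $\xi$ be a transcendental real number. The exponent $\lambda_n(\xi)$ is the supremum of the $\lambda$ for which
$$1\le x_0\le H,\qquad \max_{1\le j\le n}|x_0\xi^j-x_j|\le H^{-\lambda}$$
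has an integer solution for arbitrarily large $H$. Requiring a solution for all large $H$ defines $\widehat\lambda_n(\xi)$.

Mahler's exponent $w_n(\xi)$ is the supremum of the $w$ such that $|P(\xi)|\le H(P)^{-w}$ for infinitely many integer polynomials $P$ of degree at most $n$. Koksma's exponent $w_n^*(\xi)$ is defined likewise by $|\xi-\beta|\le H(\beta)^{-w-1}$, with $\beta$ algebraic of degree at most $n$. One has $w_1=\lambda_1$ and $w_n^*\le w_n$. The *spectrum* of an exponent, or of a tuple of exponents, is its set of values at transcendental numbers.

### Known results

Dirichlet's theorem and an observation of Bugeaud [Bu10] give
$$\lambda_n(\xi)\ge\max\Big\{\frac1n,\frac{\lambda_1(\xi)-n+1}{n}\Big\}.\tag{1}$$
The main theorem of Schleischitz [S] states that if $\lambda_n(\xi)>1$, then (1) is an equality and $\widehat\lambda_j(\xi)=1/j$ for $j\le n$. He deduced that $\lambda_n$ takes every value in $[1,\infty]$ on the Cantor set.

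Bugeaud and Laurent [BL] asked whether the spectrum of $\lambda_n$ is $[1/n,\infty]$. This is also the first problem listed in [S]. The best results I know of are these.

- The answer is yes for $n=1$ (classical) and for $n=2$ [BDV, VV]. Badziahin and Shulga [BSh] settled $n=3$ in 2026.
- Badziahin and Bugeaud [BB] proved that the spectrum contains $[\frac{n+4}{3n},\infty]$, and that $\dim\{\lambda_n=\lambda\}=\frac{2}{n(1+\lambda)}$ on this interval.
- The metric results of Beresnevich [Be] and Badziahin [Ba] cover $[\frac1n,\frac2{2n-1}]$.

For every $n\ge4$ this leaves a gap, which tends to $(0,1/3)$ as $n\to\infty$.

### New results

For $1\le w\le\infty$, let $G(w)$ be the set of transcendental $\xi$ such that
$$\lambda_n(\xi)=\max\Big\{\frac1n,\frac{w-n+1}{n}\Big\}\qquad\text{for all }n\ge1.$$
Thus $\xi\in G(w)$ means that $\lambda_1(\xi)=w$ and that (1) is an equality for every $n$.

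For an integer $b\ge2$ and $\mathcal A\subset\{0,\dots,b-1\}$ with $|\mathcal A|\ge2$, let $K$ be the set of numbers in $[0,1]$ having a base-$b$ expansion with digits in $\mathcal A$.

**Theorem 1.** *Let $1\le w\le\infty$.*

*(i) $\dim G(w)=2/(1+w)$. By Jarník's theorem, this is the dimension of the whole set $\{\lambda_1=w\}$.*

*(ii) $G(w)\cap K$ is uncountable and has dimension at least $\dim K/(1+w)$.*

Taking $w=n\lambda+n-1$ solves the problem of Bugeaud and Laurent.

**Corollary 2.** *For every $n$, the spectrum of $\lambda_n$ is $[1/n,\infty]$, and every value is attained on $K$. Moreover $\dim\{\lambda_n=\lambda\}\ge \frac2{n(1+\lambda)}$ for all $\lambda\ge1/n$.*

We can also prescribe the amount by which equality in (1) fails.

**Theorem 3.** *Let $\omega_1\le\omega_2\le\cdots$ satisfy $d\le\omega_d\le\infty$ for all $d$. There are uncountably many transcendental $\xi$ such that, for all $n\ge1$,*
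$$w_n(\xi)=w_n^*(\xi)=\omega_n,\qquad \widehat\lambda_n(\xi)=\frac1n,\qquad
\lambda_n(\xi)=\max_{1\le d\le n}\frac{\omega_d-n+d}{(d-1)\omega_d+n}.\tag{2}$$
*Terms with $\omega_d=\infty$ are understood as limits.*

The fractions in (2) appear as lower bounds in [BB, Theorem 3.1], for a variant of $w_d$. The next statement completes the relation between $\lambda_1$ and $\lambda_n$ found in [S].

**Corollary 4.** *For $n\ge2$, the spectrum of $(\lambda_1,\lambda_n)$ is exactly the set of $(w,\lambda)$ with $1\le w\le\infty$ and*
$$\max\Big\{\frac1n,\frac{w-n+1}n\Big\}\le\lambda\le\max\Big\{1,\frac{w-n+1}n\Big\}.$$

Theorem 3 also shows that monotonicity and $w_n\ge n$ are the only constraints on Mahler's exponents. This settles the case $w_n=w_n^*$ of the Main Problem of [Bu04, §3.4]. The constructions of Schmidt, R. C. Baker and Bugeaud presented in [Bu04, Chapter 7] require exponents of order at least $n^3$.

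We do not determine the exact dimension of $\{\lambda_n=\lambda\}$ in the remaining range.

### Method

We take a random base-$b$ expansion and overwrite sparse blocks with the digits of algebraic numbers. The digits after a block form a real random variable. The digits before it, read backwards, form a $p$-adic random variable for each prime $p\mid b$. Non-divergence in these variables reduces the problem to an inequality for rational spaces of polynomials, which we prove using Wronskians.

Lemma 6 adapts the non-divergence method of Kleinbock and Margulis [KM]; see also [K, KT]. Lemma 7 is a form of the parametric Subspace Theorem [Sm, FW]. Breuillard and de Saxcé [BS] combined these two tools in another setting. The use of rational transforms of fixed algebraic numbers as approximants goes back to Schmidt's construction of $T$-numbers.

## 2. Lattices of polynomials

Fix $n\ge1$ and put $N=n+1$. Logarithms are to base $b$, and $x_+=\max(x,0)$. Implied constants never depend on the parameters $t,m,M$. They depend on a subspace only when it is stated to be fixed.

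Let $E$ be the space of real polynomials of degree at most $n$, and $E_{\mathbb Z}$ its integer lattice. The norm $|\cdot|$ makes the monomials orthonormal. Linear maps and Euclidean norms are extended to exterior powers. A vector $v\in\bigwedge^rE$ has coordinates $v_I$, where $I\subset\{0,\dots,n\}$ and $|I|=r$. Over $\mathbb Q_p$ we put $|v|_p=\max_I|v_I|_p$.

The *Plücker vector* of a rational subspace $V$ of dimension $r$ is a generator of $\bigwedge^r(V\cap E_{\mathbb Z})$. For any Euclidean norm and any lattice $\Lambda$ commensurable with $E_{\mathbb Z}$, the numbers $f_V=\log\operatorname{covol}(V\cap\Lambda)$ satisfy the standard inequality
$$f_{V\cap W}+f_{V+W}\le f_V+f_W.\tag{3}$$

**Exponents.** For $\xi$ in a fixed bounded interval and $t\ge0$, put $\|P\|_{\xi,t}^2=|P|^2+b^{2t}P(\xi)^2$. On exterior powers,
$$\|v\|_{\xi,t}^2=|v|^2+b^{2t}|\iota_\xi v|^2,\qquad \iota_\xi=\sum_{j=0}^n\xi^j\iota^{(j)},\tag{4}$$
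where $\iota^{(j)}$ is contraction with the functional "coefficient of $X^j$".

Let $D_r(\xi,t)$ be the least norm of the Plücker vector of an $r$-dimensional rational subspace. If $\mu_1\le\dots\le\mu_N$ are the successive minima of $E_{\mathbb Z}$, Minkowski's second theorem gives
$$D_r\asymp\mu_1\cdots\mu_r,\qquad D_N\asymp b^t,\qquad D_r\ll b^{rt/N}.\tag{5}$$
For $r=n$, the norm in dual coordinates is $\asymp\max(|x|,b^t\max_j|x_0\xi^j-x_j|)$. Putting $b^t=H^{1+w}$ or $b^t=H^{1+\lambda}$ in the definitions gives the usual dictionary [SS]:
$$\frac1{1+w_n}=\liminf_{t\to\infty}\frac{\log D_1}t,\qquad
\frac1{1+\lambda_n}=\liminf_{t\to\infty}\frac{\log D_n}t,\qquad
\frac1{1+\widehat\lambda_n}=\limsup_{t\to\infty}\frac{\log D_n}t.\tag{6}$$
We may restrict $t$ to integers.

**Changing the point.** For a nonsingular $2\times2$ matrix $\rho$, acting by Möbius transformations, put $P|\rho=(\rho_{21}X+\rho_{22})^nP(\rho X)$. Suppose that $\rho$ has integer entries of size at most $H$, that $\xi,\xi'\in[0,1]$, and that $|\xi-\rho\xi'|\le b^{-t}$. Then $P\mapsto P|\rho$ maps $E_{\mathbb Z}$ injectively into itself, and $\|P|\rho\|_{\xi',t}\ll H^n\|P\|_{\xi,t}$. Hence
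$$D_r(\xi,t)\gg H^{-nr}D_r(\xi',t).\tag{7}$$

**Wronskians.** Put $\tau_yF(X)=F(X+y)$. For a scalar or vector polynomial $R$, let $[R]$ be the largest absolute value of a coefficient. The Wronskian of $v=F_0\wedge\dots\wedge F_{r-1}\ne0$ is the nonzero polynomial
$$W_v(y)=(\tau_yv)_{\{0,\dots,r-1\}}=\det\big(F_i^{(j)}(y)/j!\big)_{0\le i,j<r}.$$
By compactness of the Grassmannian, over $\mathbb R$ or a fixed $\mathbb Q_p$,
$$[W_v]\gg|v|\qquad\text{for all decomposable }v.\tag{8}$$

Let $V$ be rational of dimension $r$, and let $\alpha$ be real algebraic of degree $d$. Let $o_0<\dots<o_{r-1}$ be the orders of vanishing at $\alpha$ of the nonzero elements of $V$, and let $e_0<\dots<e_{r-1}$ be their degrees. The Wronskian vanishes at $\alpha$ to order at least $\sum(o_i-i)$ and has degree at most $\sum(e_i-i)$. It has rational coefficients, so
$$d\sum_i(o_i-i)\le\sum_i(e_i-i)\le r(N-r).\tag{9}$$

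## 3. Non-divergence

Call a random variable $U$ in the unit ball of $\mathbb R$ or $\mathbb Q_p$ *diffuse* if $\Pr(|U-a|\le\varepsilon)\ll\varepsilon^\kappa$ for some $\kappa>0$, uniformly in $a$ and $\varepsilon$.

**Lemma 5.** *Fix finitely many $U_\nu$, each a diffuse variable or a pair of independent diffuse real variables. Let $R_\nu$ be nonzero vector polynomials of bounded degree and dimension, and put $f=\sum_\nu\log|R_\nu(U_\nu)|$. Then*
$$\sup f=\sum_\nu\log[R_\nu]+O(1),\qquad \Pr(f<\sup f-u)\le Cb^{-\kappa u}\quad(u>0),$$
*where $C$, $\kappa>0$ and the $O(1)$ term are uniform in the $R_\nu$.*

*Proof.* We always have $|R(U)|\ll[R]$. By a union bound it suffices to prove $\Pr(|R(U)|\le\varepsilon[R])\ll\varepsilon^{\kappa'}$ for a single polynomial. Choosing a coordinate, we may assume that $R$ is scalar.

In one variable, write $R=c\prod(X-\rho_i)$ over the algebraic closure, with $\deg R\le D$. Then $[R]\ll|c|\prod\max(1,|\rho_i|)$. If $\varepsilon$ is small and $|R(U)|\le\varepsilon[R]$, some root satisfies $|U-\rho_i|\ll\varepsilon^{1/D}\max(1,|\rho_i|)$. This forces $|\rho_i|\le2$. So $U$ lies in one of at most $D$ sets of diameter $O(\varepsilon^{1/D})$, and diffuseness applies.

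For two independent variables, apply this estimate to each variable in turn, with $\varepsilon^{1/2}$ in place of $\varepsilon$. ∎

**Lemma 6.** *Let $\Omega=S^{\mathbb N}$, with $S$ finite, carry the uniform product measure. For each rational $V\subset E$ let $f_V:\Omega\to\mathbb R$ be continuous, and let $\phi$ be convex on $\{0,\dots,N\}$. Assume that*

*(a) inequality (3) holds pointwise;*

*(b) $\Pr(f_V<\sup_Bf_V-u\mid B)\le Cb^{-\kappa u}$ for all $V$, all cylinders $B$ and all $u>0$;*

*(c) $\sup_\Omega f_V\ge\phi(\dim V)$ for all $V$.*

*Then, with probability at least $1-C'b^{-\kappa u/N}$, we have $f_V\ge\phi(\dim V)-u$ for all $V$ simultaneously. Here $C'$ depends only on $C,\kappa,N,|S|$.*

*Proof.* By convexity, subtracting $\phi(\dim V)$ preserves (3), so assume $\phi=0$. Choose $u_0>0$ with $Cb^{-\kappa u_0}<1/|S|$. By (b), the supremum of $f_V$ drops by at most $u_0$ from a cylinder to any of its children.

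Given $x\in\Omega$, follow the cylinders $\Omega=B_0\supset B_1\supset\cdots$ containing $x$, and build a chain $\mathcal F$ of subspaces, initially empty. Call $V$ *eligible* if it is not in $\mathcal F$ and is comparable under inclusion with every member of $\mathcal F$. At step $j$, as long as some eligible $V$ has $\sup_{B_j}f_V<0$, add the first such $V$ in a fixed enumeration. There are at most $N+1$ additions in all.

Suppose $V$ is added at step $j$. By (c), $j\ge1$. Since $V$ was eligible at the end of step $j-1$, we have $\sup_{B_{j-1}}f_V\ge0$, and so $\sup_{B_j}f_V\ge-u_0$. For each $i$, the cylinders at which the $i$-th addition occurs are disjoint, and each determines the subspace added. By (b), outside a set of measure $O(b^{-\kappa u})$,
$$-u\le f_V(x)<0\qquad\text{for all $V$ in the final chain }\mathcal F.$$
By continuity, every $V$ that is eligible for the final chain has $f_V(x)\ge0$.

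Take such an $x$, and write $\mathcal F\cup\{0,E\}$ as $0=V_0\subsetneq\dots\subsetneq V_k=E$. For any rational $W$, put $W_i=(W\cap V_i)+V_{i-1}$. Each $W_i$ is eligible or belongs to $\mathcal F$, so $f_{W_i}(x)\ge-u$. By (3),
$$f_{W\cap V_i}-f_{W\cap V_{i-1}}\ge f_{W_i}-f_{V_{i-1}}.$$
Summing over $i$ gives
$$f_W(x)\ge\sum_{i=1}^kf_{W_i}(x)-\sum_{i=1}^{k-1}f_{V_i}(x)\ge-Nu.$$
Replace $u$ by $u/N$. ∎

## 4. A consequence of the Subspace Theorem

We use the Subspace Theorem of Schmidt and Schlickewei [Sm, Sl] in the following form.

*Let $p$ range over a finite set of places of $\mathbb Q$ including $\infty$. For each $p$, let $L_{p,1},\dots,L_{p,k}$ be independent linear forms in $k\ge2$ variables with algebraic coefficients in $\mathbb Q_p$. For any $\eta>0$, the nonzero $x\in\mathbb Z^k$ with $\prod_{p,i}|L_{p,i}(x)|_p\le|x|^{-\eta}$ lie in finitely many proper rational subspaces.*

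Fix independent linear forms $L_0,\dots,L_n$ on $E$ with real algebraic coefficients. Given reals $t_i\in[0,t]$ and integers $s_j\in[0,nt]$, consider the norm and lattice
$$\|F\|^2=\sum_ib^{2t_i}L_i(F)^2,\qquad\Lambda=\bigoplus_jb^{s_j}\mathbb ZX^j.$$
Write $t(I)=\sum_{i\in I}t_i$, $s(J)=\sum_{j\in J}s_j$ and $L_I=\bigwedge_{i\in I}L_i$. If $V$ has Plücker vector $v$, the covolume of $V\cap\Lambda$ is
$$\mathcal H(V)=\Big(\sum_Ib^{2t(I)}L_I(v)^2\Big)^{1/2}\prod_{p\mid b}\max_J|b^{-s(J)}v_J|_p.\tag{10}$$
Hence, for fixed $V$,
$$\log\mathcal H(V)=\operatorname{wt}(V)+O_V(1),\qquad \operatorname{wt}(V):=\max_{L_I(v)\ne0}t(I)+\max_{v_J\ne0}s(J).\tag{11}$$

**Lemma 7.** *For each $\varepsilon>0$ the following holds for all large $t$, uniformly in the $t_i$ and $s_j$. If $\phi\ge0$ is convex and $\operatorname{wt}(V)\ge\phi(\dim V)$ for all rational $V$, then $\log\mathcal H(V)\ge\phi(\dim V)-\varepsilon t$ for all rational $V$.*

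*Proof.* Suppose there is a sequence of counterexamples with $t\to\infty$. Let $\mu_i$ be the successive minima of $\Lambda$. Both $\log\mu_i$ and $\phi(r)$ are $O(t)$. Pass to a subsequence on which $(\log\mu_i)/t\to\ell_i$ and $\phi(r)/t\to\psi(r)$. By Minkowski's second theorem, we reach a contradiction once we show that
$$\ell_1+\dots+\ell_r\ge\psi(r)\qquad(0\le r\le N).\tag{12}$$
For $r=0$ and $r=N$ this follows from (11). Since $\psi$ is convex, it remains to check the indices $r$ with $\ell_r<\ell_{r+1}$.

Fix such an $r$. Let $V$ be spanned by vectors attaining the first $r$ minima, and let $u$ generate $\bigwedge^r(V\cap\Lambda)$. Then $\mathcal H(V)=\|u\|\le\mu_1\cdots\mu_r$. If $V$ is constant along a subsequence, (11) gives (12).

Let $U\subset\bigwedge^rE$ be a rational subspace of least dimension $k$ that contains $u$ for infinitely many terms, and keep only those terms. If $k=1$, then $V$ is constant. Suppose that $k\ge2$.

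By Mahler's theorem on compound bodies [Sm, Chapter IV], the first two minima of $\bigwedge^r\Lambda$ are $\asymp\mu_1\cdots\mu_r$ and $\asymp\mu_1\cdots\mu_{r-1}\mu_{r+1}$. So, for some $\eta>0$, the covolume of $U\cap\bigwedge^r\Lambda$ is $\gg\|u\|^kb^{\eta t}$.

Now apply (11) to the fixed subspace $U$ of $\bigwedge^rE$, with forms $L_I$ and weights $t(I),s(J)$. It gives $k$ forms $L_I$ ($I\in\mathcal I$) independent on $U$, and $k$ coordinates ($J\in\mathcal J$) independent on $U$, such that this covolume is
$$\asymp\prod_{I\in\mathcal I}b^{t(I)}\prod_{J\in\mathcal J}b^{s(J)}.$$
We may assume that $\mathcal I$ and $\mathcal J$ are constant along the sequence. Since $|L_I(u)|\le b^{-t(I)}\|u\|$ and $u_J\in b^{s(J)}\mathbb Z$, we get
$$\prod_{I\in\mathcal I}|L_I(u)|\prod_{p\mid b}\prod_{J\in\mathcal J}|u_J|_p\ll b^{-\eta t}.$$
Also $|u|\le b^{O(t)}$. The Subspace Theorem, applied in $U$, puts $u$ in one proper subspace of $U$ for infinitely many terms. This contradicts the choice of $U$. ∎

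## 5. One block of prescribed digits

Let $d\ge1$ be an integer and $\omega\ge d$. For $0\le r\le N$, define
$$\theta_r(d,\omega)=\frac{r+(r+d-N)_+\,(\omega-n)/d}{\omega+1}\qquad\text{if }d\le n\le\omega,$$
and $\theta_r(d,\omega)=r/N$ otherwise. The two expressions agree at $\omega=n$. The function $r\mapsto\theta_r$ is convex, with $\theta_0=0$ and $\theta_N=1$, so $\theta_r\le r/N$. For $d\le n\le\omega$,
$$\theta_1=\frac1{\omega+1},\qquad \theta_n=\frac{d-1}d+\frac{N-d}{d(\omega+1)},\qquad \frac1{\theta_n}-1=\frac{\omega-n+d}{(d-1)\omega+n}.\tag{13}$$
In particular $\theta_1$ and $\theta_n$ are non-increasing in $\omega$. We define them at $\omega=\infty$ as limits.

In this section $\omega$ is finite, $\alpha=\sum_{j\ge1}c_jb^{-j}$ is a base-$b$ expansion of an algebraic number of degree $d$, and $m,M$ are integers with
$$1\le m\le M\le d(\omega+1)m.$$

**Lemma 8.** *For every $t\ge0$ there are $t_0,\dots,t_n\ge0$ such that*
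$$t_a+\dots+t_n\le(t-aM)_+\qquad(0\le a\le n),\tag{14}$$
*and such that every rational $V$ of dimension $r$, with vanishing orders $o_i$ at $\alpha$, satisfies*
$$\sum_it_{o_i}+dm\sum_i(o_i-i)\ge\theta_r(d,\omega)\,t.\tag{15}$$

*Proof.* If $d>n$, every nonzero rational $V$ has $o_0=0$. Take $t_0=t$ and the other $t_i$ zero.

Let $d\le n$. Replacing $\omega$ by $\max(\omega,n)$, we may assume $\omega\ge n$. Put $\Delta=d(\omega+1)m\ge M$. If $t\ge N\Delta$, take $t_i=t/N$ for all $i$. Then (14) holds, and (15) follows from $\theta_r\le r/N$.

If $t\le N\Delta$, take $t_i=\min\{\Delta,(t-i\Delta)_+\}$. The sum in (14) is $(t-a\Delta)_+$, so (14) holds. Both sides of (15) are affine in $t$ between consecutive multiples of $\Delta$. We may therefore assume $t=a\Delta$ with $a\in\{0,\dots,N\}$.

Let $k$ be the number of $i$ with $o_i<a$. Then
$$\sum_i t_{o_i}=k\Delta,\qquad \sum_i(o_i-i)\ge(r-k)(a-k),\qquad r-k\le N-a.$$
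After dividing (15) by $dm$, it suffices to prove
$$k(\omega+1)+(r-k)(a-k)-ar\ \ge\ \frac ad\,(r+d-N)_+(\omega-n).$$
The left side equals $k(\omega+1-a-r+k)$, which is at least $k(\omega-n)$. So we need only $dk\ge a(r+d-N)$, that is,
$$d(a-k)\le a(N-r).$$
This is trivial if $k=a$. If $k=r$, then $d(a-r)\le N(a-r)\le a(N-r)$. Otherwise $k<\min(a,r)$, so $r\le(r-k)(k+1)\le(r-k)a$. Then (9) gives
$$d(r-k)(a-k)\le r(N-r)\le(r-k)\,a(N-r).\qquad∎$$

Let $(x_j)_{j\in\mathbb Z}$ be independent and uniformly distributed on $\mathcal A$.

**Proposition 9.** *Let $\xi\in[0,1]$ have $j$-th digit $c_j$ for $m<j\le M$, and $x_j$ for all other $j\ge1$. For every $\varepsilon>0$ there is $T_0=T_0(\alpha,\omega,n,\varepsilon)$, independent of $m$ and $M$, with the following property. If $t\ge\max(m,T_0)$, then with probability at least $1-t^{-2}$,*
$$\log D_r(\xi,t)\ge(\theta_r(d,\omega)-\varepsilon)\,t\qquad(1\le r\le N).$$
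*If $t=m\ge T_0$, the same holds with $r/N$ in place of $\theta_r(d,\omega)$.*

*Proof.* **Step 1: change of variables.** Put $q=b^m$ and
$$Y=\sum_{i\ge1}x_{M+i}b^{-i}\in[0,1],\qquad Z_p=\sum_{i\ge0}x_{m-i}b^i\in\mathbb Z_p\quad(p\mid b).$$
These variables are diffuse. For $Y$, fixing all but the first $k$ digits leaves $|\mathcal A|^k$ equally likely values, which are $b^{-k}$-separated. For $Z_p$, choose $h$ with $|b|_p^h<|a-a'|_p$ for all distinct $a,a'\in\mathcal A$. Fixing all digits except those of $b^0,b^h,\dots,b^{(k-1)h}$ leaves $|\mathcal A|^k$ equally likely values, which are $|b|_p^{kh}$-separated.

We have $\xi=\alpha+z+y$, where
$$z=\sum_{j=1}^m(x_j-c_j)b^{-j},\qquad y=b^{-M}(Y-y_0),\qquad -z\equiv\frac{z_0-Z_p}q\pmod{\mathbb Z_p}.$$
Here $y_0\in[0,1]$ and $z_0\in\mathbb Z$ are not random. Since $\|P\|_{\xi,t}\asymp\|\tau_zP\|_{\alpha+y,t}$, we may work with the lattice $\tau_zE_{\mathbb Z}$ and the norm $\|\cdot\|_{\alpha+y,t}$.

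Let $f_V$ be the logarithm of the covolume of $V\cap\tau_zE_{\mathbb Z}$ in this norm, and let $v$ be the Plücker vector of $V$. Multiplying $\tau_{-z}v$ by $\prod_{p\mid b}|\tau_{-z}v|_p$ gives a primitive integer vector. Also, translation by an element of $\mathbb Z_p$ preserves $|\cdot|_p$. Hence
$$f_V=\log\|v\|_{\alpha+y,t}+\sum_{p\mid b}\log|\tau_{(z_0-Z_p)/q}\,v|_p.\tag{16}$$

View $f_V$ as a continuous function of the sequence of pairs $(x_{M+i},x_{m+1-i})$, $i\ge1$. Condition (a) of Lemma 6 is (3). By (4), each term of (16) is the logarithm of the norm of a vector polynomial of bounded degree in $Y$ or $Z_p$. On a cylinder, these variables are fixed affine images of variables with the original joint law. So Lemma 5 gives condition (b), with uniform constants.

**Step 2: the supremum of $f_V$.** Let $r=\dim V\ge1$. By Lemma 5, we must bound the coefficients of these polynomials from below.

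Put $L_i(F)=F^{(i)}(\alpha)/i!$ and $u=\tau_\alpha v$, so that $u_I=L_I(v)$. By (4),
$$\|v\|_{\alpha+y,t}\asymp|u|+b^t\Big|\sum_jb^{-Mj}(Y-y_0)^j\iota^{(j)}u\Big|.$$
Shifting the variable by $y_0$ changes the size of the coefficients by a bounded factor, and $|\iota^{(j)}u|\ge|u_I|$ for $j=\min I$. So the polynomial at the real place has a coefficient of size
$$\gg\max_Ib^{(t-M\min I)_+}|L_I(v)|\ \ge\ \max_Ib^{t(I)}|L_I(v)|,$$
where the $t_i$ come from Lemma 8 and we used (14).

At a prime $p\mid b$, the substitution $Z\mapsto z_0-Z$ preserves $[\,\cdot\,]$. One coordinate of $\tau_{Z/q}v$ is
$$W_v(Z/q)=q^{\binom r2}W_{v'}(Z),$$
where $v'$ is the image of $v$ under $F(X)\mapsto F(X/q)$. With $s_j=jm$, we have $v'_J=b^{-s(J)}v_J$. By (8), the polynomial at $p$ has a coefficient of size
$$\gg|q|_p^{\binom r2}\max_J|b^{-s(J)}v_J|_p.$$
Since $\prod_{p\mid b}|q|_p=q^{-1}$, comparison with (10) gives
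$$\sup f_V\ge\log\mathcal H(V)-m\tbinom r2-O(1).\tag{17}$$

**Step 3: conclusion.** Let $o_i$ and $e_i$ be as in (9). Triangular bases of $V$ show that $L_I(v)\ne0$ for $I=\{o_i\}$ and $v_J\ne0$ for $J=\{e_i\}$. By (9) and (15),
$$\operatorname{wt}(V)\ge\sum_it_{o_i}+m\sum_ie_i\ge\theta_rt+m\tbinom r2.$$
The right side is convex in $r$. Lemma 7 and (17) therefore give $\sup f_V\ge(\theta_r-\varepsilon/2)t$ for all $V$, once $t$ is large. This also holds trivially for $V=0$.

Apply Lemma 6 with $\phi(r)=(\theta_r-\varepsilon/2)t$ and $u=\varepsilon t/3$. The exceptional probability is exponentially small in $t$, which proves the first assertion.

If $t=m$, changing the digits after position $m$ changes $D_r$ by a bounded factor, by (7). We may then take $M=m$ and $\omega=d$, and $\theta_r(d,d)=r/N$. ∎

## 6. Proofs of Theorem 3, Theorem 1(ii) and Corollary 4

### The construction

For Theorem 3, let $\mathcal D$ be the set of all positive integers. For Theorem 1(ii), let $\mathcal D=\{1\}$ and $\omega_1=w$. For each $d\in\mathcal D$ fix an algebraic $\alpha_d\in[0,1]$ of degree $d$. We take $\alpha_1=0.aaa\ldots$ with $a\in\mathcal A$.

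Choose a sequence $(d_k)$ in $\mathcal D$ taking each value infinitely often, and put $\omega'_k=\min(\omega_{d_k},d_k+k)$. Set $M_0=0$, and choose integers inductively so that
$$m_k>kM_{k-1},\qquad m_k\ge\max_{n\le k}T_0(\alpha_{d_k},\omega_k',n,1/k),\qquad M_k=\lfloor d_k(\omega'_k+1)m_k\rfloor.$$
Let $\xi$ have the same $j$-th digit as $\alpha_{d_k}$ when $m_k<j\le M_k$, and the random digit $x_j$ elsewhere. The law of $\xi$ has no atoms. So $\xi$ is almost surely transcendental, and every set of full measure is uncountable.

We claim that almost surely, for all $n$ and for $r\in\{1,n\}$,
$$\liminf_{t\to\infty}\frac{\log D_r(\xi,t)}t=\min_{d\in\mathcal D}\theta_r(d,\omega_d).\tag{18}$$

**Lower bound.** Let $\xi_k$ be the number in which only the $k$-th block is overwritten. For $m_k\le t<m_{k+1}$, the difference $\xi-\xi_k$ lies within $b^{-t}$ of an element of $b^{-M_{k-1}}\mathbb Z\cap[-1,1]$. By (7),
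$$\log D_r(\xi,t)\ge\log D_r(\xi_k,t)-O(1+t/k).$$
Proposition 9 and the Borel–Cantelli lemma show that almost surely, for all large integers $t$,
$$\log D_r(\xi,t)\ge\big(\theta_r(d_k,\omega'_k)-o(1)\big)t.$$
Since $\omega'_k\le\omega_{d_k}$, this proves "$\ge$" in (18).

At $t=m_k$, the last part of Proposition 9 gives in the same way $\log D_n\ge(n/N-o(1))t$. By (5) and (6), $\widehat\lambda_n(\xi)=1/n$.

**Upper bound.** Fix $d\in\mathcal D$ and let $k\to\infty$ with $d_k=d$. There is $z_k\in b^{-m_k}\mathbb Z\cap[-1,1]$ such that $\beta_k=\alpha_d+z_k$ satisfies $|\xi-\beta_k|\le b^{-M_k}$. If $P$ is the minimal polynomial of $\alpha_d$ over $\mathbb Z$, then
$$P_k(X)=b^{dm_k}P(X-z_k)$$
is an integer polynomial of height $\ll b^{dm_k}$ vanishing at $\beta_k$. In particular,
$$w_d^*(\xi)\ge\omega_d.\tag{19}$$

By (5), the left side of (18) is at most $r/N$, so we need only consider $d\le n\le\omega_d$. At $t=M_k$, the polynomials $X^iP_k$ with $0\le i\le n-d$ are independent and have norm $\ll b^{dm_k}$. Hence
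$$\log\mu_{N-d}\le\Big(\frac1{\omega_d+1}+o(1)\Big)t.$$
Moreover,
$$D_1\le\mu_{N-d},\qquad D_n\asymp b^t/\mu_N,\qquad \mu_N^d\gg b^t\mu_{N-d}^{-(N-d)}.$$
By (13), these give $\log D_r\le(\theta_r(d,\omega_d)+o(1))t$ for $r=1$ and $r=n$. This proves (18).

### Proof of Theorem 3

By (6), (13) and (18), $w_n(\xi)=\omega_n$. By (19), also $w_n^*(\xi)=\omega_n$. The same formulas show that $\lambda_n(\xi)$ is the maximum of the fractions in (2) over those $d\le n$ with $\omega_d\ge n$. The omitted fractions are at most $1/n$, while the one with $d=n$ is at least $1/n$. This proves (2). ∎

### Proof of Theorem 1(ii)

Here $\xi\in K$, and (18) gives $\xi\in G(w)$ almost surely. At least $(1/(1+w)-o(1))j$ of the first $j$ digits are random. So an interval of length $b^{-j}$ has probability
$$\ll|\mathcal A|^{-(1/(1+w)-o(1))j}.$$
Since $\dim K=\log|\mathcal A|$, the mass distribution principle gives the dimension bound. ∎

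### Proof of Corollary 4

The inequalities are necessary by (1) and Schleischitz's theorem. Conversely, apply Theorem 3 with $\omega_1=w$ and $\omega_d=\max(d,w,s)$ for $d\ge2$. The value of $\lambda_n$ in (2) depends continuously on $s\in[1,\infty]$.

For $\omega\ge n$, the last fraction in (13) is non-increasing in $d$. So at $s=1$ the value is $\max\{1/n,(w-n+1)/n\}$. At $s=\infty$ the terms with $d\ge2$ equal $1/(d-1)$, so the value is $\max\{1,(w-n+1)/n\}$. Every intermediate value is therefore attained. ∎

## 7. Proof of Theorem 1(i)

The upper bound is Jarník's theorem, so assume $w<\infty$ and take $b=2$. To obtain full dimension we need approximants with many different denominators. We therefore replace digits by Möbius maps.

**The alphabet.** Fix a large $Q$, and consider the matrices
$$g=\begin{pmatrix}a'&a\\q'&q\end{pmatrix}\in SL_2(\mathbb Z),\qquad Q/2<q\le Q,\quad 0<a,q'<q.$$
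There is one for each reduced fraction $a/q\in(0,1)$ with $q$ in this range, and $0<a'\le\min(a,q')$. The maps $g$ and $g^{\mathsf T}$ send $[0,1]$ into itself, with derivatives between $(2Q)^{-2}$ and $4Q^{-2}$.

The left endpoints of their images are $a/q$ and $q'/q$. Each of these fractions determines $g$, and distinct fractions are $Q^{-2}$-separated. So we can select a set $\mathcal G$ of at least $cQ^2$ matrices, with $c>0$ absolute, such that the intervals $g[0,1]$ are pairwise disjoint, and so are the intervals $g^{\mathsf T}[0,1]$.

In a product $\gamma$ of such matrices, the lower right entry $q(\gamma)$ is the largest entry, and
$$q(\gamma)q(\gamma')\le q(\gamma\gamma')\le2q(\gamma)q(\gamma').$$
Let $(g_j)_{j\in\mathbb Z}$ be independent and uniform on $\mathcal G$, and put $\gamma_m=g_1\cdots g_m$. By Kingman's subadditive ergodic theorem, almost surely $(\log q(\gamma_m))/m\to\chi$, for a constant $0<\chi\le\log(2Q)$.

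**One block.** Fix $m$ and $t$. Put $\bar q=2^{\chi m}$, $A=\lceil\bar q^{\,w-1}\rceil$, and
$$Y=\lim_{j\to\infty}g_{m+1}\cdots g_{m+j}(0),\qquad Z=\lim_{j\to\infty}g_m^{\mathsf T}\cdots g_{m-j}^{\mathsf T}(0),\qquad \xi^{(m)}=\gamma_m(Y/A).$$
The variables $Y$ and $Z$ are independent. They are diffuse, because the intervals of depth $j$ have mass $|\mathcal G|^{-j}$ and are separated by $\gg(2Q)^{-2j}$.

Define linear maps of $E$ by
$$\sigma_zX^j=X^j(1-zX)^{n-j},\qquad \delta_qX^j=q^{2j-n}X^j.$$
Now let $a',a,q',q$ denote the entries of $\gamma_m$. The map $P\mapsto F=P|\gamma_m$ is an automorphism of $E_{\mathbb Z}$. The factorization
$$\gamma_m=\begin{pmatrix}1&a/q\\0&1\end{pmatrix}\begin{pmatrix}1/q&0\\0&q\end{pmatrix}\begin{pmatrix}1&0\\q'/q&1\end{pmatrix}$$
gives $\tau_{a/q}P=\delta_q\sigma_{q'/q}F$. We have $|Z-q'/q|\le q^{-2}$, because $Z\in\gamma_m^{\mathsf T}[0,1]$. Also $\delta_q\sigma_z=\sigma_{q^2z}\delta_q$. Hence
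$$|P|\asymp|\delta_q\sigma_ZF|,\qquad |P(\xi^{(m)})|\asymp q^{-n}|F(Y/A)|.$$
Almost surely, replacing $q$ by $\bar q$ costs a factor $2^{o(m)}$, uniformly in $F$ and $t$. Up to this factor, $\|P\|_{\xi^{(m)},t}$ is therefore a Euclidean norm $\|F\|_*$, whose extension to exterior powers is
$$\|v\|_*^2=|\delta_{\bar q}\sigma_Zv|^2+2^{2t}\bar q^{\,-2n}|\delta_{\bar q}\sigma_Z\iota_{Y/A}v|^2.$$

We apply Lemma 6 to $f_V=\log\|v\|_*$, viewed as a function of the pairs $(g_{m+i},g_{m+1-i})$, $i\ge1$. Condition (a) is (3). The quantity $\|v\|_*$ is the norm of a vector polynomial of bounded degree in $(Y,Z)$. On a cylinder, $Y$ and $Z$ are Möbius images of variables with the original law, and the denominators of these maps vary by a factor at most $2$ on $[0,1]$. After clearing denominators, Lemma 5 gives condition (b).

For condition (c), note that reversing the coefficients conjugates $\sigma_z$ to $\tau_{-z}$. Note also that $\delta_{\bar q}$ multiplies the coordinate $\{N-r,\dots,n\}$ by $\bar q^{\,r(N-r)}$. By (8) and Lemma 5, every real decomposable $u\in\bigwedge^rE$ satisfies
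$$\sup_Z|\delta_{\bar q}\sigma_Zu|\gg\bar q^{\,r(N-r)}|u|.\tag{20}$$
A Plücker vector $v$ of rank $r\ge1$ has $|\iota^{(j)}v|\ge1$ for some $j\le N-r$. Hence $\sup_Y|\iota_{Y/A}v|\gg A^{-(N-r)}$.

Apply (20) to $v$ and to $\iota_{Y/A}v$, which is decomposable of rank $r-1$. Using $(r-1)(N-r+1)-n=(r-2)(N-r)$, we get
$$\sup\|v\|_*\gg\bar q^{\,r(N-r)}\max\{1,\;2^t(\bar q^{\,2}A)^{-(N-r)}\}.$$
Put $\omega=\max(n,w)$. Then $\bar q^{\,2}A\le2\bar q^{\,\omega+1}$, and $\max(1,x)\ge x^{r/(\omega+1)}$ for $x>0$. It follows that
$$\sup\|v\|_*\gg2^{rt/(\omega+1)}.$$
By Lemma 6, for $t\ge2$, with probability at least $1-t^{-2}$, all Plücker vectors satisfy
$$\log\|v\|_*\ge\frac{rt}{\omega+1}-O(\log t).\tag{21}$$

**Infinitely many blocks.** Let $m_k=k!$, $A_k=\lceil2^{(w-1)\chi m_k}\rceil$ and $h_k=\operatorname{diag}(1,A_k)$, so that $h_k(x)=x/A_k$. Define
$$\Gamma_1=g_1,\qquad\Gamma_{k+1}=\Gamma_kh_k\,g_{m_k+1}\cdots g_{m_{k+1}},\qquad\xi=\lim_{k\to\infty}\Gamma_k(0).$$

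Two sequences $(g_i)_{i\ge1}$ that differ among their first $j$ terms give points at distance
$$\gg(2Q)^{-2j}\prod_{m_k<j}A_k^{-1}\ \ge\ (2Q)^{-(w+1+o(1))j}.$$
So the law of $\xi$ has no atoms, and $\xi$ is almost surely transcendental. By the mass distribution principle, every set of full measure has dimension at least
$$\frac{\log|\mathcal G|}{(w+1)\log(2Q)}.\tag{22}$$

We have $\Gamma_k=\rho_k\gamma_{m_k}$, where $\rho_k=\Gamma_{k-1}h_{k-1}\gamma_{m_{k-1}}^{-1}$ is a nonsingular integer matrix with entries of size at most $2^{o(m_k)}$. Both $\xi$ and $\rho_k\xi^{(m_k)}$ lie in $\Gamma_{k+1}[0,1]$, an interval of length at most $2^{-m_{k+1}}$.

For each integer $t\in[m_k,m_{k+1})$, apply (7), and (21) with $m=m_k$. By the Borel–Cantelli lemma, almost surely
$$\log D_n(\xi,t)\ge\Big(\frac n{\omega+1}-o(1)\Big)t.$$
By (6), almost surely $\lambda_n(\xi)\le\max\{1/n,(w-n+1)/n\}$ for every $n$.

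For the reverse inequality, let $Q_k$ be the lower right entry of $\Gamma_k$. It is the largest entry, so $Q_k=2^{(\chi+o(1))m_k}$ almost surely. The rational number $\Gamma_k(0)$ has denominator at most $Q_k$, and
$$|\xi-\Gamma_k(0)|\le\frac{\det\Gamma_k}{Q_k^2A_k}=Q_k^{-w-1+o(1)}.$$
Thus $\lambda_1(\xi)\ge w$, and (1) shows that $\xi\in G(w)$ almost surely. Letting $Q\to\infty$ in (22) gives $\dim G(w)\ge2/(1+w)$. ∎

## References

[Ba] D. Badziahin, *Simultaneous Diophantine approximation to points on the Veronese curve*, Adv. Math. 468 (2025), 110213.

[BB] D. Badziahin, Y. Bugeaud, *On simultaneous rational approximation to a real number and its integral powers, II*, arXiv:1906.05508.

[BSh] D. Badziahin, N. Shulga, *Simultaneous Diophantine approximation on the three-dimensional Veronese curve: the complete Hausdorff dimension story*, arXiv:2608.25335.

[Be] V. Beresnevich, *Rational points near manifolds and metric Diophantine approximation*, Ann. of Math. 175 (2012).

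[BDV] V. Beresnevich, D. Dickinson, S. Velani, *Diophantine approximation on planar curves and the distribution of rational points*, Ann. of Math. 166 (2007).

[BS] E. Breuillard, N. de Saxcé, *A subspace theorem for manifolds*, J. Eur. Math. Soc. 26 (2024).

[Bu04] Y. Bugeaud, *Approximation by Algebraic Numbers*, Cambridge Tracts in Mathematics 160, 2004.

[Bu10] Y. Bugeaud, *On simultaneous rational approximation to a real number and its integral powers*, Ann. Inst. Fourier 60 (2010).

[BL] Y. Bugeaud, M. Laurent, *Exponents of Diophantine approximation*, in *Diophantine Geometry*, Edizioni della Normale, 2007.

[FW] G. Faltings, G. Wüstholz, *Diophantine approximations on projective spaces*, Invent. Math. 116 (1994).

[K] D. Kleinbock, *An extension of quantitative nondivergence and applications to Diophantine exponents*, Trans. Amer. Math. Soc. 360 (2008).

[KM] D. Kleinbock, G. Margulis, *Flows on homogeneous spaces and Diophantine approximation on manifolds*, Ann. of Math. 148 (1998).

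[KT] D. Kleinbock, G. Tomanov, *Flows on S-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).

[S] J. Schleischitz, *On the spectrum of Diophantine approximation constants*, Mathematika 62 (2016).

[Sl] H. P. Schlickewei, *The p-adic Thue–Siegel–Roth–Schmidt theorem*, Arch. Math. 29 (1977).

[Sm] W. M. Schmidt, *Diophantine Approximation*, Lecture Notes in Mathematics 785, Springer, 1980.

[SS] W. M. Schmidt, L. Summerer, *Parametric geometry of numbers and applications*, Acta Arith. 140 (2009).

[VV] R. C. Vaughan, S. Velani, *Diophantine approximation on planar curves: the convergence theory*, Invent. Math. 166 (2006).
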